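\documentclass[11pt]{amsart}

\usepackage{fullpage}
\usepackage{amsthm, amsmath, amssymb, mathtools}
\usepackage[hidelinks]{hyperref}
\usepackage{enumerate}

\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{prop}[equation]{Proposition}
\newtheorem{thm}[equation]{Theorem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\Mcal}{\mathcal{M}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\Xt}{\widetilde{X}}
\newcommand{\Yt}{\widetilde{Y}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\dvg}{\operatorname{div}}
\newcommand{\abs}[1]{\left\lvert#1\right\rvert}

\title{The singly periodic Scherk surfaces are the only
desingularizations of two intersecting planes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a connected properly immersed minimal surface in $\R^3$ is a singly periodic Scherk surface as soon as one of its tangent cones at infinity consists of two distinct planes, each of multiplicity one. We assume no periodicity, symmetry, curvature bound, or restriction on the topology. This settles the Scherk uniqueness conjecture of Meeks except for surfaces all of whose tangent cones at infinity are double planes. Meeks and Wolf had proved the conjecture for surfaces with infinite symmetry group. We show that the surface is generated, under two reflections, by a disc which is graphical with respect to two Killing fields, and we prove that this disc is unique by means of a conservation law related to the heat flow on entire functions.
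\end{abstract}

\maketitle

\section{Introduction}

In \cite{Scherk} H.~F.~Scherk discovered the singly periodic minimal surfaces that bear his name. Up to similarity they form a one-parameter family, and from afar each of them looks like two intersecting planes. They are the local models for the desingularization of intersecting minimal surfaces, as in \cite{Kapouleas}, and it is natural to ask whether there are any other models. The Scherk uniqueness conjecture of W.~H.~Meeks (see \cite{MeeksWolf} and \cite{MeeksPerez}) predicts that there are none. It asserts that a connected properly immersed minimal surface in $\R^3$ having area at most $2\pi r^2$ in every ball of radius $r$ is a plane, a catenoid, or a singly periodic Scherk surface.

In \cite{MeeksWolf} Meeks and M.~Wolf proved the conjecture for surfaces with infinite symmetry group. The main case is that of a periodic surface, whose quotient has finite topology. They apply Alexandrov reflection and then a continuity argument in a finite-dimensional moduli space. The classification by J.~P\'erez and M.~Traizet \cite{PerezTraizet} of the genus-zero examples with Scherk ends also takes place in a quotient. Without periodicity one faces a surface of infinite genus whose handles may have any sizes and positions. Even the uniqueness of its tangent cone at infinity is then in question; P.~Gallagher \cite{Gallagher} obtained it under a hypothesis confining the topology to a region about a line.

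Here we answer the question about models with no auxiliary hypothesis. By a \emph{blow-down} of $M$ we mean a varifold limit of $r_k^{-1}M$ for some sequence $r_k \to \infty$.

\begin{thm}[Desingularizations of two intersecting planes]
\label{main}
Let $M$ be a connected properly immersed minimal surface in $\R^3$. If some blow-down of $M$ consists of two distinct planes, each of multiplicity one, then $M$ is a singly periodic Scherk surface.
\end{thm}

Our plan resembles the one by which N.~Kapouleas and D.~Wiygul \cite{KW} characterize certain desingularizations of Clifford tori. They reduce the surface, by reflections, to one disc in a chamber, and they show by the maximum principle that the disc is graphical with respect to a Killing field and is unique. Our chamber is a quarter of $\R^3$, and our Killing fields are the translations normal to its two walls. As in \cite{Schoen} and \cite{MeeksWolf}, graphicality and the reflections themselves come from moving planes.

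Unlike in \cite{KW}, the boundary of our disc is not prescribed. It has infinitely many vertices at unknown heights, so uniqueness requires another argument. Graphicality makes the square of the Gauss map a quotient of two real entire functions with interlacing real zeros. We vary both functions by the heat flow. The backward heat flow draws the imaginary parts of the zeros of an entire function together, an observation going back to N.~G.~de~Bruijn \cite{deBruijn} (see \cite{CSV} for the equations of motion). We apply this to all fibers of the Gauss map at once, and we find that the first variation of area has a strict sign unless the disc is Scherk's. This is Theorem \ref{unique_disc}, proved in Section \ref{sec:disc}. In Section \ref{sec:planes} we use it twice: first for surfaces at bounded distance from two planes, and then in an iteration over scales, in the spirit of L.~Simon's work \cite{Simon} on cylindrical cones, which shows that the distance is always bounded.

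For the conjecture as stated above we obtain the following consequence.

\begin{thm}[Surfaces with the area growth of two planes]
\label{area_growth}
Let $M$ be a connected properly immersed minimal surface in $\R^3$ having area at most $2\pi r^2$ in every ball of radius $r$. Then $M$ is a plane, or $M$ is a singly periodic Scherk surface, or every blow-down of $M$ is a plane of multiplicity two.
\end{thm}

The conjecture also predicts that only the catenoid falls under the third alternative. We do not prove this. Both theorems are proved at the end of Section \ref{sec:planes}.

\section{Notation and conventions}

We use coordinates $(x,y,z)$ on $\R^3$, call the $z$-axis \emph{the axis}, and set $R:=\sqrt{x^2+y^2}$. We write $\B_r(q)$ for the open ball of center $q$ and radius $r$, and $\B_r:=\B_r(0)$. The components of a unit normal $\nu$ along the gradients of $x,y,z,R$ are $\nu_x,\nu_y,\nu_z,\nu_R$. With $d_E$ the distance from a set $E$, we put
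\begin{equation}
  \delta(E,E';\B):=\max\Bigl\{\sup_{E\cap\B}d_{E'},\ \sup_{E'\cap\B}d_E\Bigr\}.
\end{equation}
We fix a smooth $\phi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$.

Given $\theta\in(0,\pi/2)$, we set $A:=\cos\theta$ and $B:=\sin\theta$, and for $\alpha,\beta\in\{\pm1\}$ we define
\begin{equation}
  W_{\alpha\beta}:=\{(\alpha A\sigma,\beta B\sigma,z) \;:\; \sigma\geq0,\ z\in\R\},
  \qquad
  n_{\alpha\beta}:=(\alpha B,-\beta A,0),
  \qquad
  \Pi_\theta:=\bigcup_{\alpha,\beta}W_{\alpha\beta}.
\end{equation}
Thus each \emph{wing} $W_{\alpha\beta}$ is a half-plane with Euclidean coordinates $(\sigma,z)$ and unit normal $n_{\alpha\beta}$. A \emph{cross of angle $\theta$} is a set congruent to $\Pi_\theta$. Angles will be taken from a fixed compact interval $I\subset(0,\pi/2)$ symmetric about $\pi/4$. Unless we say otherwise, constants $C$ and those implicit in $O(\cdot)$ depend only on $I$ and $\phi$.

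The singly periodic Scherk surfaces of angle $\theta$ are the complete minimal surfaces whose stereographic Gauss map $g$ is a coordinate on a four-punctured sphere and whose height differential is
\begin{equation}
\label{scherk}
  \frac{c\,g\,dg}{g^4+2g^2\cos2\theta+1},
  \qquad c\in\R\setminus\{0\}
\end{equation}
(see \cite{Karcher}). Such a surface has a vertical period $T$ proportional to $\abs{c}$, and its four ends are asymptotic to half-planes parallel to the wings of $\Pi_\theta$. By scaling and continuity in $\theta$, a suitable translate $\Sigma$ of it satisfies
\begin{equation}
\label{scherk_size}
  \delta(\Sigma,\Pi_\theta;\R^3)\leq CT,
  \qquad
  \int_{\Sigma\cap\{0<z<T\}}\nu_z^2\geq T^2/C.
\end{equation}

Finally, $\Mcal$ denotes the set of connected, nonflat, properly embedded minimal surfaces having area at most $2\pi r^2$ in every ball of radius $r$. We record two standard consequences of regularity theory.

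\begin{prop}[Limits in $\Mcal$]
\label{limits}
Every sequence in $\Mcal$ subconverges, as varifolds and locally in the Hausdorff sense, either to a member of $\Mcal$ or to a sum of at most two planes. The convergence is smooth and of multiplicity one near each point of density less than $2$. Every blow-down of a member of $\Mcal$ is a sum of two planes, possibly equal, through the origin.
\end{prop}

\begin{proof}
A varifold limit is stationary and integral \cite{Allard}, is a cycle mod $2$ \cite{White}, and has area ratios at most $2$. The same holds for its tangent cones and blow-downs. The link of such a cone is a geodesic network \cite{AllardAlmgren} with even valences, counting multiplicity. If all valences are $2$, the cone is a single plane. Otherwise some point of the link has density $2$, so by monotonicity the cone is invariant under translation in that direction. It then consists of four half-planes whose unit conormals sum to zero, and hence of two planes.

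If the limit has a point of density $2$, it is a cone about that point and so a sum of two planes. If not, the limit and the convergence are smooth by \cite{Allard}. Each component has density at least $1$ at infinity, with equality only for a plane, so a nonflat component is the only component. The last assertion follows in the same way.
\end{proof}

\begin{prop}[Wings]
\label{wings}
There is $L_0\geq1$, depending only on $I$, with the following property. Suppose that
\begin{equation}
\label{close}
  M\in\Mcal,\qquad \theta\in I,\qquad \delta(M,\Pi_\theta;\B_{r_*})\leq h,
\end{equation}
where $h>0$ and $r_*\in(0,\infty]$. Then $M$ contains the graphs, in the directions $n_{\alpha\beta}$, of functions $u_{\alpha\beta}$ on $W_{\alpha\beta}\cap\{\sigma\geq L_0h\}\cap\B_{r_*/2}$, and the rest of $M\cap\B_{r_*/3}$ lies in $\{R\leq2L_0h\}$. Moreover
\begin{equation}
\label{wing_estimates}
  \abs{\nabla^ju_{\alpha\beta}}\leq Ch\sigma^{-j}\ \ (j\leq2),
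  \qquad
  \abs{\Delta u_{\alpha\beta}}\leq Ch^3\sigma^{-4},
  \qquad
  \abs{\nu_z}+\abs{\nu_R}\leq\frac{Ch}{h+R}\ \text{ on }M\cap\B_{r_*/3}.
\end{equation}
\end{prop}

\begin{proof}
Consider a sequence of such data and points in $\B_{r_*/2}$ with $R/h\to\infty$. Rescale by $1/R$ about the nearest points on the axis. Any limit agrees as a set with a cross in the unit ball. By \ref{limits} it is that cross, and the convergence is smooth off the axis. This yields $L_0$ and the graphs, with small gradient and $\abs{u_{\alpha\beta}}\leq h$. Interior estimates for the minimal surface equation give \eqref{wing_estimates}.
\end{proof}

By the area bound, for $0<r'\leq r$ the part of $M\in\Mcal$ where $R\leq r'$ and $\abs{z-z_0}\leq r$ has area at most $Crr'$. We use this without comment when integrating functions of $R$.

\section{Uniqueness of the generating disc}
\label{sec:disc}

We call $M\in\Mcal$ \emph{graphical} if $\delta(M,\Pi_\theta;\R^3)<\infty$ for some $\theta$, if $M$ is invariant under the reflections through the \emph{walls} $\{x=0\}$ and $\{y=0\}$, and if for one choice of $\nu$
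\begin{equation}
\label{graphical}
  \nu_x>0\ \text{ on }M\cap\{x>0\},
  \qquad
  \nu_y<0\ \text{ on }M\cap\{y>0\}.
\end{equation}
Such a surface is generated under the two reflections by $D:=M\cap\{x\geq0,\ y\geq0\}$.

\begin{thm}[Uniqueness of the generating disc]
\label{unique_disc}
If $M$ is graphical, then $D$ is a quarter of a singly periodic Scherk surface of angle $\theta$, and $M$ is that surface.
\end{thm}

Throughout this section $M$ is graphical and constants may depend on $M$. We write $w=t+\ii s$ and $\HH:=\{s>0\}$.

\subsection*{Parametrization}

\begin{prop}[Geometry of $D$]
\label{disc_geometry}
There is a homeomorphism $\overline{\HH}\to D$, conformal on $\HH$, of the form $w\mapsto(X(w),Y(w),t)$. It has the following properties.
\begin{enumerate}[(i)]
\item\label{bounded} On $\HH$ we have $X_s,Y_s>0$, and the harmonic functions $\Xt:=X-As$ and $\Yt:=Y-Bs$ are bounded and nonnegative.
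\item\label{pressure} As $s\to\infty$, the function $p:=A\Xt+B\Yt$ tends, uniformly in $t$, to a constant $p_\infty>0$.
\item\label{hull} Every sequence of vertical translates of $M$ subconverges smoothly to a graphical surface with the same $\theta$ and $p_\infty$.
\item\label{vertices} The \emph{vertices}, that is the $t\in\R$ with $X=Y=0$, form a doubly infinite sequence whose gaps lie in $[1/C,C]$. On the intervals between them we have alternately $X=Y_s=0$ and $Y=X_s=0$.
\end{enumerate}
\end{prop}

\begin{proof}
Being symmetric, embedded, and nonflat, $M$ meets the walls orthogonally. By \eqref{graphical} the critical points of $z|_M$ are exactly the points of $M$ on the axis. Near such a point $M$ is the graph of a function even in $x$ and in $y$, whose leading nonconstant term is a multiple of $\Re(x+\ii y)^{2n}$. By \eqref{graphical} we have $n=1$. So $z$ is strictly monotone along $\partial D$, also through the corners, where $\partial D$ passes from one wall to the other.

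Along a level curve of $z$ in the interior of $D$ the coordinates $x$ and $y$ increase together, by \eqref{graphical}. Such a curve therefore runs from a point of $\partial D$ to infinity, and by \ref{wings} there is exactly one at each height. Each point of $\partial D$ is the initial point of one of them, and $\partial D$ stays at bounded distance from the axis. Hence $\partial D$ is a single curve and $D$ is a closed topological half-plane.

Let $s$ be a harmonic conjugate of $t:=z$ on $D$ which increases along the level curves. It is constant on $\partial D$, and we take the constant to be $0$. At any point $s$ is the integral of $\abs{\nabla z}$ along the level curve from $\partial D$. A monotone curve has bounded length in a bounded set, and on the wing \eqref{wing_estimates} gives $ds=(1+O(\sigma^{-2}))\,d\sigma$ along the curve. So $s-R$ is bounded. This gives the parametrization and the boundedness of $\Xt$ and $\Yt$. Their boundary values are nonnegative, which proves (\ref{bounded}).

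The functions $P:=X_s+\ii X_t$ and $Q:=Y_s+\ii Y_t$ are holomorphic, and conformality reads $P^2+Q^2=1$. Equivalently,
\[
  2A(P-A)+2B(Q-B)=-(P-A)^2-(Q-B)^2.
\]
Harnack's inequality on $\HH$ gives
\begin{equation}
\label{harnack}
  \abs{P-A}=\abs{\nabla\Xt}\leq\Xt/s,
  \qquad
  \abs{Q-B}=\abs{\nabla\Yt}\leq\Yt/s.
\end{equation}
Therefore $\abs{\nabla p}\leq Cp^2s^{-2}$. As $\partial D$ is not the axis, $p>0$ on $\HH$, and so $\abs{\nabla(1/p)}\leq Cs^{-2}$. Thus $1/p$ tends uniformly to a finite constant, which is positive because $p$ is bounded. This is (\ref{pressure}).

By \ref{limits} a limit of vertical translates either belongs to $\Mcal$ or equals $\Pi_\theta$. In the latter case the boundary values of the translates of $p$ would tend to zero locally uniformly, contradicting (\ref{pressure}) and the Poisson formula. In the former case the limit inherits the weak form of \eqref{graphical}. The strict form follows from the maximum principle for the Jacobi fields $\nu_x$ and $\nu_y$, since the limit is not flat. This proves (\ref{hull}).

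There is at least one vertex, since otherwise $X$ or $Y$ would extend evenly to a nonconstant positive harmonic function on $\C$. The same holds for every limit in (\ref{hull}), and these limits meet the axis transversely. Both bounds on the gaps follow.
\end{proof}

With $P$ and $Q$ as in the proof we define
\begin{equation}
  G:=P+\ii Q,
  \qquad
  m:=G^2,
  \qquad
  m_\infty:=e^{2\ii\theta}.
\end{equation}
Then $1/G=P-\ii Q$, and the Weierstrass data of $D$ are $g=\ii G$ and $dw$. Since $X_s+\ii Y_s=(G+1/\overline{G})/2$, we have $0<\arg G<\pi/2$, so $m$ maps $\HH$ into $\HH$. Between vertices $m$ is real and nonzero. At a vertex $t_0$ the function $\sqrt{w-t_0}$ is a conformal coordinate on $M$, in which $g$ has a simple zero or pole. Hence $m$ extends to a real meromorphic function on $\C$ whose zeros and poles are simple and are exactly the vertices. On $\R$ we have $m'>0$, so zeros and poles alternate. By \eqref{harnack}, $m\to m_\infty$ uniformly as $s\to\infty$. In \ref{disc_geometry}(\ref{hull}) the translates of $m$ converge, locally uniformly in the spherical metric, to the corresponding function for the limit surface.

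\begin{prop}[A criterion]
\label{criterion}
Suppose that the local inverses of $m$ at two consecutive zeros have the same imaginary part on some nonempty open set. Then $M$ is a Scherk surface of angle $\theta$, and
\begin{equation}
\label{mobius}
  \frac{m-m_\infty}{m-\overline{m}_\infty}=e^{2\pi\ii(w-t_1)/T}
\end{equation}
for some $t_1\in\R$, where $T>0$ is determined by $\theta$ and $p_\infty$.
\end{prop}

\begin{proof}
The two inverses differ by a real constant $T$, which is then a period of $m$. So $m$ is a meromorphic function of $e^{2\pi\ii w/T}$ with one simple pole and with limits $m_\infty$ at $0$ and $\overline{m}_\infty$ at $\infty$. This gives \eqref{mobius}, whose logarithmic derivative expresses $dw$ in the form \eqref{scherk}. By scaling, $p_\infty/T$ depends only on $\theta$.
\end{proof}

\subsection*{A meromorphic vector field}
Let $E$ be a real entire function of order at most one with simple zeros exactly at the poles of $m$, for example their canonical product. We set
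\begin{equation}
  b:=E'/E,
  \qquad
  V=V_1+\ii V_2:=m''/m'+2b.
\end{equation}
(If $mE$ and $E$ both evolve by the heat equation, their quotient has initial velocity $m'V$.) The function $V$ is real and regular on $\R$, the poles of its two terms cancelling, and $m'V$ is holomorphic on $\HH$.

\begin{prop}[Fibers of $m$]
\label{fibers}
\hspace{.1in}
\begin{enumerate}[(i)]
\item\label{count} For all $a\in\HH$ and $r\geq1$ the equation $m(w)=a$ has at most $Cr$ solutions with $\abs{w}\leq r$. All solutions lie in $\HH$.
\item\label{velocity} If $a\in\HH\setminus\{m_\infty\}$ is a regular value of $m$ and $m(w)=a$, then
\[
  V_2(w)=-2\sum_{w'\in m^{-1}(a)\setminus\{w\}}\frac{s-s'}{\abs{w-w'}^2},
\]
where $s':=\Im w'$ and the sum converges absolutely.
\end{enumerate}
\end{prop}

\begin{proof}
Let $d(w)$ be the distance from $w$ to the set of vertices. By \eqref{harnack} and the compactness of the translates of $m$ we have $\abs{m}\leq C(1+1/d)$. Fix real points at which $m=1$ and $m=-1$. At one of them $\abs{m-a}/(1+\abs{a})\geq1/2$, while everywhere this quotient is at most $1+\abs{m}$. Since $m$ has $O(r)$ poles in a disc of radius $r\geq1$, Jensen's formula about that point gives (\ref{count}).

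The function $f:=(m-a)E$ is entire of order at most one, and its zeros are the points $w'\in m^{-1}(a)$. The quotient $(m-a)/(m-\overline{a})$ is a meromorphic inner function on $\HH$, hence a Blaschke product times $e^{\ii\lambda w}$ with $\lambda\geq0$. Its limit as $s\to\infty$ is nonzero, so $\lambda=0$. By Hadamard's factorization,
\[
  \Im\frac{f'(\zeta)}{f(\zeta)}=c+\sum_{w'}\Im\frac{1}{\zeta-w'}
\]
for a constant $c$; the sum converges absolutely by (\ref{count}) and the Blaschke condition. For real $\zeta$ both the left side and the sum equal half the derivative of the argument of the Blaschke product. So $c=0$. Finally, as $\zeta\to w$, the difference $f'(\zeta)/f(\zeta)-1/(\zeta-w)$ tends to $f''(w)/2f'(w)=V(w)/2$.
\end{proof}

We keep the notation $d$ and define
\[
  \Gamma:=(\Xt+\Yt)(\abs{P'}+\abs{Q'}),
  \qquad
  \gamma:=\begin{cases}1/d & \text{if }s\leq1,\\ s^{-3/2} & \text{if }s>1.\end{cases}
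\]
Note that $\gamma$ is integrable over vertical half-strips of unit width, uniformly in their position.

\begin{prop}[Estimates for $V$]
\label{V_estimates}
On $\HH$ we have
\begin{equation}
\label{pointwise}
  s^2(\abs{P'}^2+\abs{Q'}^2)+\Gamma\,(1+\abs{V(w)-V(t)})\leq C\gamma,
\end{equation}
and $V(t)-2b(t+\ii)$ is bounded for $t\in\R$. For all $r,S\geq1$ and $\kappa\in\R$,
\begin{equation}
\label{hardy}
  \frac1r\int_{-r}^r\abs{b(t+\ii S)-b(\ii S+\ii r)}^2dt
  \leq
  4\int_\R\abs{\Im b(t+\ii S)-\kappa}^2\frac{r\,dt}{r^2+t^2}.
\end{equation}
\end{prop}

\begin{proof}
Summing over the poles $t_j$ of $m$, we have $b'=-\sum(w-t_j)^{-2}$ and $\Im b=-\sum s\abs{w-t_j}^{-2}$. So $\abs{\Im b}+s\abs{b'}\leq C$ for $s\geq1$. These formulas also show that in \ref{disc_geometry}(\ref{hull}) the translates of $b$ converge modulo real constants. Then so do the translates of $V$, near $\R$ and away from the critical points of the limit of $m$, and the products of these normalized translates with the translates of $m'$ converge throughout $\HH$. By compactness $V(t)-2b(t+\ii)$ is bounded, and for $s\leq1$
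\[
  \Xt+\Yt\leq Cd^{1/2},
  \qquad
  (\abs{P'}+\abs{Q'})(1+\abs{V(w)-V(t)})\leq Cd^{-3/2}.
\]
For $s\geq1$ the functions $G$ and $1/G$ are bounded, and interior estimates for $\Xt$ and $\Yt$ give $\abs{P'}+\abs{Q'}\leq C\abs{m'}\leq Cs^{-2}$ and $\abs{m''}\leq Cs^{-3}$. Also $\abs{b(w)-b(t+\ii)}\leq C\log s$ there. This proves \eqref{pointwise}.

A holomorphic function $f$ on the unit disc with bounded imaginary part lies in the Hardy space $H^2$, and $\|f-f(0)\|^2=2\|\Im f-\Im f(0)\|^2\leq2\|\Im f-\kappa\|^2$. Transferring this to $\{s>S\}$ with base point $\ii S+\ii r$ gives \eqref{hardy}.
\end{proof}

\subsection*{A conservation law}
We set $\Psi:=\abs{P-A}^2+\abs{Q-B}^2$. Then
\begin{equation}
\label{laplacian}
  \Delta\Psi=4(\abs{P'}^2+\abs{Q'}^2)=\mu(m)\abs{m'}^2,
  \qquad
  \mu(a):=\tfrac12\bigl(\abs{a}^{-1}+\abs{a}^{-3}\bigr).
\end{equation}

\begin{prop}[First variation along $V$]
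\label{conservation}
For every $\chi\in C_c^\infty(\C)$ and $c\in\R$,
\[
  \abs{\int_\HH\chi\,s\,V_2\,\Delta\Psi}
  \leq
  C\int_\HH\abs{\nabla\chi}\,\Gamma\,\abs{V-c}.
\]
\end{prop}

\begin{proof}
The argument applies equally to $V-c$, so we take $c=0$. Define on $\HH$ the vector field
\[
  J:=s\,(V_2\Psi_t-V_1\Psi_s,\ V_1\Psi_t+V_2\Psi_s)
    -2\Xt\,(\Im VP',\ \Re VP')
    -2\Yt\,(\Im VQ',\ \Re VQ').
\]
By \eqref{harnack}, $\abs{J}\leq C\Gamma\abs{V}$. In particular $J$ is bounded near the poles of $V$, which are zeros of $m'$. By the Cauchy--Riemann equations the first term has divergence $sV_2\Delta\Psi+V_1\Psi_t+V_2\Psi_s$. The other two together have divergence
\[
  -2\Re\bigl(\overline{(P-A)}\,VP'+\overline{(Q-B)}\,VQ'\bigr)=-V_1\Psi_t-V_2\Psi_s.
\]
Thus $\dvg J=sV_2\Delta\Psi$. This is locally integrable on $\overline{\HH}$, since $V_2=O(s)$ near each real point. It remains to show that $J$ has no flux through $\R$.

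Between vertices either $\Xt=0$, or $P$ is imaginary and so $\Re VP'=0$. The same holds for $\Yt$ and $Q$. So the second component of $J$ vanishes there.

Near a vertex $t_0$ write $w-t_0=de^{\ii\psi}$. Up to exchanging $X$ and $Y$ we have the expansions
\[
  X=\lambda d^{1/2}\cos(\psi/2)+O(d),
  \qquad
  Y=\lambda d^{1/2}\sin(\psi/2)+O(d),
\]
which may be differentiated, with the same $\lambda>0$ in both by conformality. Then $\Psi=\lambda^2/2d+O(d^{-1/2})$, whose leading term is radial, so the first term of $J$ has radial component $O(d^{-1/2})$. The radial component of the remaining terms is
\[
  -2V(t_0)\,(X\,\partial_dX_t+Y\,\partial_dY_t)+O(d^{-1/2})
  =\frac{\lambda^2V(t_0)}{2d}\cos\psi+O(d^{-1/2}).
\]
As $\int_0^\pi\cos\psi\,d\psi=0$, the flux through small semicircles about $t_0$ tends to zero. Hence $\int\chi\dvg J=-\int\nabla\chi\cdot J$.
\end{proof}

\subsection*{Proof of Theorem \ref{unique_disc}}
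Define a symmetric measure $\Lambda$ on ordered pairs of distinct points of $\HH$ by
\[
  \int f\,d\Lambda:=\int_\HH\ \sum_{w\neq w'\in m^{-1}(a)}f(w,w')\ \mu(a)\,da,
\]
where $da$ is Lebesgue measure. For $r\geq1$ put $\eta:=\phi(\abs{w}/r)$, $\eta':=\phi(\abs{w'}/r)$, and
\[
  F:=\frac{s-s'}{\abs{w-w'}},
  \qquad
  N_r:=\frac{(\eta-\eta')(s+s')}{\abs{w-w'}},
  \qquad
  \mathcal{I}_r:=-\int_\HH\eta^2sV_2\,\Delta\Psi.
\]
By \ref{criterion} it suffices to show that $\int F^2d\Lambda=0$.

For almost every $a$, symmetrizing the sum in \ref{fibers}(\ref{velocity}) gives
\begin{equation}
\label{fiberwise}
  -\sum_{w\in m^{-1}(a)}\eta^2sV_2
  =\sum_{w\neq w'}\frac{(\eta^2s-\eta'^2s')(s-s')}{\abs{w-w'}^2}
  =\frac12\sum_{w\neq w'}\Bigl[(\eta^2+\eta'^2)F^2+(\eta+\eta')FN_r\Bigr].
\end{equation}
By \eqref{laplacian} and the area formula, the integral of the left side against $\mu(a)\,da$ is $\mathcal{I}_r$. From \ref{fibers}(\ref{count}), treating $\abs{w}\leq2r$ and $\abs{w}>2r$ separately, we get
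\[
  \sum_{w'\in m^{-1}(m(w))\setminus\{w\}}\frac{(\eta-\eta')^2}{\abs{w-w'}^2}\leq\frac{Cr}{r^2+\abs{w}^2}.
\]
Hence, by the symmetry of $\Lambda$ and \eqref{pointwise},
\begin{equation}
\label{N_bound}
  \int N_r^2\,d\Lambda\leq C\int_\HH\frac{r}{r^2+t^2}\,s^2\Delta\Psi\leq C.
\end{equation}
Next, the function $t\mapsto\int_0^\infty\gamma\,ds$ has bounded $L^2$ norm on unit intervals. So \ref{conservation}, \eqref{pointwise}, and the Cauchy--Schwarz inequality give
\begin{equation}
\label{flux}
  \abs{\mathcal{I}_r}
  \leq\frac Cr\int_{-r}^r\int_0^\infty\Gamma\,\abs{V(w)-V(t)}\,ds\,dt
  +C\inf_{c\in\R}\Bigl(\frac1r\int_{-r}^r\abs{V(t)-c}^2dt\Bigr)^{1/2}.
\end{equation}
Both terms are bounded independently of $r$, by \ref{V_estimates} with $S=1$. The last summand in \eqref{fiberwise}, including the factor $1/2$, is at least $(\eta^2+\eta'^2)F^2/4-N_r^2/2$. Letting $r\to\infty$, we conclude that $F\in L^2(\Lambda)$.

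Now $N_r\to0$ pointwise, and hence weakly in $L^2(\Lambda)$ by \eqref{N_bound}, while $(\eta+\eta')F\to2F$ strongly. So \eqref{fiberwise} yields
\begin{equation}
\label{limit_identity}
  \int F^2\,d\Lambda=\lim_{r\to\infty}\mathcal{I}_r.
\end{equation}
It remains to show that the right side of \eqref{flux} tends to zero.

Consider a limit, as in \ref{disc_geometry}(\ref{hull}), of translates of $M$ by amounts tending to $\pm\infty$, and take two consecutive zeros of its function $m_*$. The local inverses of $m_*$ there are limits of translated local inverses of $m$. The contribution of the latter pairs to the finite integral $\int F^2d\Lambda$ tends to zero. So the limit satisfies the hypothesis of \ref{criterion}, and $m_*$ has the form \eqref{mobius}. The period $T$ is the same for all such limits, since $p_\infty$ is.

Each fiber of $m_*$ lies on a horizontal line, so by \ref{fibers}(\ref{velocity}) the associated field $V_*$ is a real constant. By \eqref{pointwise} and uniform integrability it follows that the integral of $\Gamma\abs{V(w)-V(t)}$ over a half-strip of unit width tends to zero as the half-strip recedes to infinity. Thus the first term in \eqref{flux} tends to zero.

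By \eqref{mobius} we also have $V_*-2b_*=m_*''/m_*'=2\pi\ii/T+O(e^{-2\pi s/T})$. Therefore, for each $S\geq1$,
\[
  \limsup_{\abs{t}\to\infty}\ \abs{V(t)-2b(t+\ii S)-2\pi\ii/T}\leq Ce^{-2\pi S/T}.
\]
The imaginary part of this estimate controls the right side of \eqref{hardy} with $\kappa=-\pi/T$, and its real part compares $V(t)$ with $2\Re b(t+\ii S)$. Taking $c=2\Re b(\ii S+\ii r)$, we see that the second term in \eqref{flux} has limit superior at most $Ce^{-2\pi S/T}$. Since $S$ is arbitrary, \eqref{limit_identity} vanishes.
\qed

\section{Desingularizations of two intersecting planes}
\label{sec:planes}

\subsection*{Balancing}
Assume \eqref{close}. We introduce two quantities which are almost independent of scale. The first measures the size of the handles: for $q$ on the axis,
\begin{equation}
  \rho(q,r):=\frac1r\int_M\phi\bigl(\abs{\,\cdot-q}/r\bigr)\,\nu_z^2.
\end{equation}
The second measures their position. We extend each $u_{\alpha\beta}$ by zero to $\{\sigma<L_0h\}$ and write
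\begin{equation}
\label{modes}
  u_{\alpha\beta}=v_0+\alpha v_1+\beta v_2+\alpha\beta v_3,
\end{equation}
with each $v_j$ a function of $(\sigma,z)$. For $j\in\{1,2\}$ and $\sigma\geq0$ we set
\[
  U^j(\pm\sigma,z):=v_j(\sigma,z)\pm v_3(\sigma,z).
\]
Thus $U:=(U^1,U^2)$ is defined on a disc in $\R^2$, or on all of $\R^2$, and $\abs{U}\leq Ch$. We write $U_r(\omega)$ for its mean with respect to the weight $\phi(\abs{\,\cdot-\omega}/r)$.

\begin{prop}[Almost conserved quantities]
\label{balancing}
Assume \eqref{close}. Let $q=(0,0,z_0)$ and $r\geq h$ satisfy $\B_{20r}(q)\subset\B_{r_*/3}$, and let $r'\in[r,2r]$.
\begin{enumerate}[(i)]
\item\label{rho} We have $\rho(q,r)\leq Ch$. If $q'$ is on the axis and $\abs{q-q'}\leq r$, then
$\abs{\rho(q,r)-\rho(q',r')}\leq Ch^{3/2}r^{-1/2}$.
\item\label{center} If $\omega=(\sigma,z_0)$ and $\abs{\sigma}\leq2r$, then
$\abs{U_r(\omega)-U_{r'}(\omega)}\leq Ch^{3/2}r^{-1/2}$.
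\item\label{center_pointwise} If in addition $\abs{\sigma}\geq2L_0h$, then
$\abs{U(\omega)-U_r(\omega)}\leq Ch^{3/2}\abs{\sigma}^{-1/2}$.
\end{enumerate}
\end{prop}

\begin{proof}
By scaling take $r=1$, and note that $h^2\log(2/h)\leq Ch^{3/2}$. Let $\chi=\chi(R)$ be a cutoff equal to $1$ for $R\leq5$ and to $0$ for $R\geq6$. We apply the identity $\int_M\dvg_M\xi=0$ to two vector fields.

The bound $\rho\leq Ch$ follows from \eqref{wing_estimates}. The function
\[
  \psi(z):=\phi(\abs{z-z_0})-\phi(\abs{z-z(q')}/r')/r'
\]
has mean zero, so it has a compactly supported primitive $\psi_1$. Put $\chi_1:=(R\chi)'$ and $\xi:=(\psi\chi x,\ \psi\chi y,\ -\psi_1\chi_1)$. Then
\[
  \dvg_M\xi
  =\psi(\chi+\chi_1)\nu_z^2-\psi\chi'R\,\nu_R^2+(\psi_1\chi_1'-\psi'\chi R)\,\nu_z\nu_R
  =2\psi\nu_z^2+O\bigl(R(\nu_z^2+\nu_R^2)\bigr).
\]
The weight multiplying $\nu_z^2$ in $\rho(q,1)-\rho(q',r')$ is $\psi+O(R)$. By \eqref{wing_estimates} all the errors integrate to $O(h^2\log(2/h))$, proving (\ref{rho}).

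The two normalized weights in (\ref{center}) are radial about $\omega$ and have equal mass. Their difference is therefore $\Delta\eta$ for a function $\eta$ supported within distance $2$ of $\omega$, with uniformly bounded derivatives. Set $\zeta(y,z):=\eta(y/B,z)$ and
\[
  \xi:=\chi\,\Bigl[(\zeta,0,0)-\zeta_z(0,z)\,(0,0,x)-\zeta_y(0,z)\,(A^2y,B^2x,0)\Bigr].
\]
The last two terms are tangent to $\Pi_\theta$, so $\xi\cdot n_{\alpha\beta}=\alpha B\,\eta(\beta\sigma,z)$ on $W_{\alpha\beta}$. They are chosen so that the symmetric part $\mathsf{S}$ of $\nabla\xi$ vanishes on the axis, whence $\abs{\mathsf{S}}\leq CR$. Consequently the part of $M$ outside the four graphs contributes $O(h^2)$ to $\int_M\dvg_M\xi$.

On the graph of $u=u_{\alpha\beta}$ over $W=W_{\alpha\beta}$, with $n=n_{\alpha\beta}$, the product of $\dvg_M\xi$ and the area factor is
\[
  \dvg_W\xi+u\dvg_W(\partial_n\xi)+2\mathsf{S}(n,\nabla u)
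  +O\bigl(\sigma\abs{\nabla u}^2+\abs{u}\abs{\nabla u}+u^2\bigr).
\]
We integrate over $\{\sigma\geq L_0h\}$ and sum over the wings. The first term contributes $O(h^2)$, because $\Pi_\theta$ is stationary. The remainder contributes $O(h^2\log(2/h))$. Integration by parts turns the two linear terms into $-u\,\Delta(\xi\cdot n)$, with a boundary term $O(h^2)$. Altogether
\[
  2B\int_{\R^2}U^1\Delta\eta=O(h^2\log(2/h)).
\]
Exchanging the roles of $x$ and $y$ treats $U^2$ and proves (\ref{center}).

Finally, the bound on $\Delta u_{\alpha\beta}$ in \eqref{wing_estimates} gives $\abs{U(\omega)-U_{\abs{\sigma}/2}(\omega)}\leq Ch^3\sigma^{-2}$. Summing (\ref{center}) over dyadic scales from $\abs{\sigma}/2$ to $r$ gives (\ref{center_pointwise}).
\end{proof}

\subsection*{Symmetries and graphicality}

\begin{prop}[Surfaces at bounded distance from a cross]
\label{bounded_case}
If $M\in\Mcal$ and $\delta(M,\Pi_\theta;\R^3)<\infty$, then a horizontal translate of $M$ is graphical. In particular $M$ is a Scherk surface of angle $\theta$.
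\end{prop}

\begin{proof}
We apply \ref{balancing} with $r_*=\infty$. By (\ref{center}), $U_r(\omega)$ converges as $r\to\infty$. The limit does not depend on $\omega$, because $\abs{\nabla U_r}\leq Ch/r$. By (\ref{center_pointwise}), $U$ tends to this limit as $\abs{\sigma}\to\infty$, uniformly in $z$.

Where $\abs{y}$ is large, $M$ consists of two graphs $x=f_\pm(y,z)=\pm A\abs{y}/B+O(h)$, and by \eqref{wing_estimates} we have $f_++f_-=2U^1(y/B,z)/B+o(1)$. After a translation in $x$, therefore,
\begin{equation}
\label{centered}
  f_++f_-\to0\quad\text{as }\abs{y}\to\infty,\text{ uniformly in }z.
\end{equation}
A translation in $y$ arranges the same with $x$ and $y$ exchanged.

The complement of $M$ has two components. One of them, $\Omega$, contains the region between the two graphs for both signs of $y$. Let $\nu$ point out of $\Omega$, and let $q^\lambda$ be the reflection of $q$ through $\{x=\lambda\}$. Call $\lambda>0$ \emph{good} if
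\[
  \nu_x(q)>0\ \text{ for all }q\in M\cap\{x\geq\lambda\}
  \qquad\text{and}\qquad
  q^\lambda\in\Omega\ \text{ for all }q\in M\cap\{x>\lambda\}.
\]
Both conditions hold at any point of the graph of $f_+$ where $f_++f_-<2\lambda$. So all large $\lambda$ are good.

Suppose that some $\lambda>0$ is not good, and let $\lambda_0>0$ be the supremum of such values. Choose values $\lambda_k\to\lambda_0$ and points $q_k$ at which one of the conditions fails for $\lambda_k$. By \eqref{centered} the $q_k$ stay at bounded distance from the axis. Translating vertically and passing to a subsequence, we obtain limits $M_*$, $\Omega_*$, and $q_*\in M_*\cap\{x\geq\lambda_0\}$, and \eqref{centered} holds for $M_*$. We claim that $\lambda_0$ is good for $M_*$.

If $M_*$ is a cross, it is a translate of $\Pi_\theta$ with axis in $\{x=0\}$, and the claim is evident. Otherwise $M_*\in\Mcal$. For each $\lambda\geq\lambda_0$ we then have $\nu_x\geq0$ on $M_*\cap\{x\geq\lambda\}$, and the reflection of this set lies in $\overline{\Omega}_*$. Suppose that the reflection touches $M_*$ at a point of $\{x<\lambda\}$, or that $\nu_x$ vanishes at a point of $M_*\cap\{x=\lambda\}$. Then the interior or the boundary maximum principle, together with analytic continuation, makes $\{x=\lambda\}$ a plane of symmetry of $M_*$. This contradicts \eqref{centered} and proves the claim.

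In both cases the convergence is smooth near $q_*$, so $\nu_x(q_k)>0$ for large $k$. If $x(q_*)>\lambda_0$, then $q_*^{\lambda_0}$ lies in the open set $\Omega_*$. If $x(q_*)=\lambda_0$, then near $q_*$ the translates of $\Omega$ are subgraphs in the $x$ direction. Either way $q_k$ satisfies the second condition too when $k$ is large, a contradiction.

So every $\lambda>0$ is good. Hence $\nu_x>0$ on $M\cap\{x>0\}$, and for $q$ in this set the open segment from $q$ to $q^0$ lies in $\Omega$. The same argument applies from the side $x<0$. Prolong the segment until it first meets $M$, at $q'$ say, so that $x(q')\leq-x(q)$. The open segment from $q'$ to its own reflection lies in $\Omega$ and so misses $q$. Therefore $q'=q^0$, and $M$ is symmetric through $\{x=0\}$. Exchanging $x$ with $y$, and $\Omega$ with the other component, gives the second symmetry and the rest of \eqref{graphical}. The last assertion is Theorem \ref{unique_disc}.
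\end{proof}

\subsection*{Improvement of the cross}

\begin{prop}[Passing to a smaller ball]
\label{improvement}
For each $K\geq1000$ there is $\epsilon_K>0$ such that if \eqref{close} holds with $r_*=K$ and $h\leq\epsilon_K$, then there is a cross $\Pi'$, whose planes differ from those of $\Pi_\theta$ by $O(h)$ in $\B_1$, with
\[
  \delta(M,\Pi';\B_1)\leq C\bigl(\rho(0,1)+K^{-2}h\bigr).
\]
The constant $C$ does not depend on $K$.
\end{prop}

\begin{proof}
Put $K':=K/100$, $L:=2L_0K^4$, and $e:=\rho(0,1)+K^{-2}h$. We first claim that, if $h$ is small enough, then for each $q$ on the axis with $\abs{q}\leq K'$ there is a horizontal vector $a_q=O(h)$ with
\begin{equation}
\label{core}
  \delta(M,\Pi_\theta+a_q;\B_{4Lh}(q))\leq Ce.
\end{equation}
Consider any sequence of data with $h_k\to0$. A subsequence of $(M_k-q_k)/h_k$ converges to a limit $M_*$ with $\delta(M_*,\Pi_{\theta_*};\R^3)\leq1$, where $\theta_*=\lim\theta_k$. By \ref{limits} and \ref{bounded_case}, $M_*$ is a Scherk surface of some period $T$ or a translate of $\Pi_{\theta_*}$, in which case we set $T:=0$. Summing \ref{balancing}(\ref{rho}) over dyadic scales, from $\ell h_k$ up to $K'$ about $q_k$ and from $K'$ down to $1$ about $0$, we get for each fixed $\ell\geq1$
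\[
  \rho(q_k,\ell h_k)\leq\rho(0,1)+C\ell^{-1/2}h_k+Ch_k^{3/2}.
\]
Divide by $h_k$, and let first $k$ and then $\ell$ tend to infinity. By the second inequality in \eqref{scherk_size} we obtain $T\leq C\liminf\rho(0,1)/h_k$. The first inequality in \eqref{scherk_size} and Hausdorff convergence now give \eqref{core} for large $k$, with a constant independent of $K$ and of the sequence. This proves the claim.

Next we approximate the functions in \eqref{modes} on $Z:=\{Lh\leq\sigma\leq2,\ \abs{z}\leq2\}$. At $(\pm\sigma,z)$ with $(\sigma,z)\in Z$ we have $\abs{U-U_{K'}}\leq ChL^{-1/2}\leq Ce$, by \ref{balancing}(\ref{center_pointwise}). Also $\abs{\nabla^jU_{K'}}\leq ChK^{-j}$ for $j\leq2$. So $U$ is within $Ce$ of an affine function at these points. Taking even and odd parts in $\sigma$, we find constants of size $O(h)$ such that on $Z$
\[
  v_1=c_1+c_1'z+O(e),
  \qquad
  v_2=c_2+c_2'z+O(e),
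  \qquad
  v_3=c_3\sigma+O(e).
\]

The function $v_0$ vanishes for a translate of $\Pi_\theta$, so \eqref{core} gives $\abs{v_0}\leq Ce$ on the diameter of the half-disc $\{\sigma>Lh,\ (\sigma-Lh)^2+z^2<K'^2\}$. On this half-disc we split $v_0$ into three parts. The first has Laplacian $\Delta v_0$ and zero boundary values; by the barrier $Ch^3((Lh)^{-2}-\sigma^{-2})$ it is $O(hL^{-2})$. The second is harmonic, equal to $v_0$ on the diameter and to zero on the semicircle; it is $O(e)$. The third is harmonic, of size $O(h)$, and zero on the diameter. By odd reflection it equals $c_0(\sigma-Lh)+O(hK^{-2})$ on $Z$, with $c_0=O(h)$. So $v_0=c_0\sigma+O(e)$ on $Z$ if $h$ is small.

The graphs over the four wings of the functions
\[
  c_0\sigma+\alpha(c_1+c_1'z)+\beta(c_2+c_2'z)+\alpha\beta c_3\sigma
\]
fit together in opposite pairs to form two planes. We let $\Pi'$ be their union. Over $Z$ the wings of $M$ and of $\Pi'$ are within $Ce$ of each other. In a ball $\B_{4Lh}(q)$ with $q$ on the axis and $\abs{q}\leq1$, the cross $\Pi'$ is within $O(Lh^2)$ of a horizontal translate $\Pi_\theta+a_q'$. Comparing with \eqref{core} at $\sigma=Lh$ gives $(a_q-a_q')\cdot n_{\alpha\beta}=O(e)$ for all $\alpha,\beta$, and so $a_q-a_q'=O(e)$. Hence $M$ and $\Pi'$ are within $Ce$ of each other in $\B_1\cap\{R\leq3Lh\}$ as well.
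\end{proof}

\subsection*{Proof of Theorem \ref{main}}
By monotonicity $M$ has area at most $2\pi r^2$ in every ball of radius $r$. A point with two preimages would make $M$ a cone, hence flat, which is impossible for a connected surface with the given blow-down. So $M\in\Mcal$. We assume $0\in M$ and choose $I$ to contain the angle of the given blow-down in its interior. From now on constants may depend on $M$, and those written $C_K$ may depend on $K$ too.

Let $H(r)$ be $1$ plus the minimum of $\delta(M,\Pi;\B_r)$ over all pairs $\Pi$ of planes, possibly equal, through the origin. Then $H$ is nondecreasing, and $H(r)/r\to0$ by \ref{limits}. We will choose $K$ large and then $\epsilon$ small. Given these, we take $r_0$ so far along the given blow-down sequence that $H(r)\leq\epsilon r$ for all $r\geq r_0$ and that a minimizing pair for $r_0$ is within $\epsilon$ of the blow-down in the unit ball. Put
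\[
  r_k:=K^kr_0,
  \qquad
  H_k:=H(r_k),
  \qquad
  h_k:=H_k/r_k\leq\epsilon,
\]
and let $\Pi_k$ be a minimizing pair for $r_k$. If $\Pi_k$ is a cross with angle in $I$, then
\begin{equation}
\label{drift}
  \text{the planes of $\Pi_{k+1}$ make angles at most $CH_{k+1}/r_k$ with those of $\Pi_k$.}
\end{equation}
In particular $\Pi_0,\Pi_1,\Pi_2$ are crosses with angles in $I$.

Suppose that $\Pi_{k+1}$ and $\Pi_{k+2}$ are crosses with angles in $I$. Let $\rho_k$ be $\rho(0,r_k)$ computed in coordinates in which $\Pi_{k+1}$ is some $\Pi_\theta$, and set $\tau_k:=(1+\rho_k)/r_k$. By \ref{balancing}(\ref{rho}) we have $\tau_k\leq C_Kh_{k+1}$. By \ref{improvement}, rescaled, there is a cross $\Pi'$ with
\[
  \delta(M,\Pi';\B_{r_k})\leq h':=C(\rho_k+K^{-2}H_{k+1}).
\]
Its axis passes within $C(1+h')$ of the origin. Otherwise \ref{wings}, applied to $\Pi'$ with a slightly larger interval of angles, would put $M\cap\B_1$ in one wing and make its normal oscillate less than it actually does. Translating $\Pi'$ so that its axis contains the origin, we obtain
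\[
  H_k\leq C_0(1+\rho_k+K^{-2}H_{k+1})
\]
with $C_0$ independent of $K$. We now fix $K\geq\max\{1000,2C_0\}$.

In coordinates adapted to $\Pi_{k+2}$, \ref{balancing}(\ref{rho}) shows that $\rho(0,r_{k+1})$ and $\rho(0,r_k)$ differ by at most $CH_{k+2}^{3/2}r_k^{-1/2}$. Passing to coordinates adapted to $\Pi_{k+1}$ turns the axis by an angle $O(H_{k+2}/r_k)$. By \eqref{wing_estimates} this changes $\rho(0,r_k)$ by $O(H_{k+2}^2r_k^{-1}\log(r_k/H_{k+2}))$, which obeys the same bound. We have thus shown that
\begin{equation}
\label{recursion}
  h_k\leq C_0\tau_k+\tfrac12h_{k+1},
  \qquad
  \tau_{k+1}\leq K^{-1}\tau_k+C_Kh_{k+2}^{3/2}.
\end{equation}

If $\Pi_0,\dots,\Pi_{n+2}$ all have angles in $I$, then summing \eqref{recursion} over $0\leq k\leq n$ gives
\[
  \sum_{k\leq n}h_k\leq C_K\epsilon+C_K\epsilon^{1/2}\sum_{k\leq n}h_k.
\]
For small $\epsilon$ the sum is therefore at most $C_K\epsilon$, uniformly in $n$. By \eqref{drift} the angle of $\Pi_{n+3}$ is then within $C_K\epsilon$ of that of $\Pi_0$, and so it lies in $I$. By induction \eqref{recursion} holds for all $k$.

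Let $\overline{h}_k:=\sup_{j\geq k}h_j$ and $\overline{\tau}_k:=\sup_{j\geq k}\tau_j$, both of which tend to zero. From \eqref{recursion} we get
\[
  \overline{h}_k\leq2C_0\overline{\tau}_k,
  \qquad
  \overline{\tau}_{k+1}\leq K^{-1}\overline{\tau}_k\bigl(1+C_K\overline{\tau}_k^{1/2}\bigr).
\]
So $\overline{\tau}_k$ decays geometrically, the product of the factors in parentheses converges, and $K^k\overline{\tau}_k$ is bounded. Hence $H_k$ is bounded. By \eqref{drift} the $\Pi_k$ converge to a cross $\Pi$ whose planes make angles at most a constant times $1/r_k$ with those of $\Pi_k$. It follows that $\delta(M,\Pi;\R^3)<\infty$, and \ref{bounded_case} completes the proof.
\qed

\subsection*{Proof of Theorem \ref{area_growth}}
If $M$ is not a plane, then it belongs to $\Mcal$, by monotonicity as above. By \ref{limits} each of its blow-downs is a sum of two planes. If the two planes are distinct for some blow-down, Theorem \ref{main} applies.
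\qed

\end{document}
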